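\documentclass[a4paper,11pt]{article}
\usepackage{jheppub}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Hm}{\mathcal{H}^{\mathrm{mem}}}

\title{Asymptotic Faithfulness in 4D Topological Quantum Field Theory: Membrane-Nets, Fermionic Geons, and Mapping Class Groups of 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\abstract{
A spherical fusion 2-category assigns to each closed oriented 3-manifold a space of membrane-nets, on which diffeomorphisms act by moving the nets. We determine the common kernel of these representations for every such manifold: a diffeomorphism acts trivially on all membrane-net spaces if and only if it is homotopic to the identity. One fixed sequence of fusion 2-categories eventually detects every other mapping class, even projectively. This is the 3+1D counterpart of the asymptotic faithfulness theorem of Andersen and Freedman--Walker--Wang.
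The main new ingredient is the construction of states in which a prime summand of space carries odd fermion parity. These states detect twists along spheres, which every theory without emergent fermions misses. Homotopically trivial diffeomorphisms, which need not be isotopic to the identity, are missed by every semisimple TQFT.
As an application, we prove that the mapping class group of every closed oriented 3-manifold is residually finite.
}

\keywords{Topological Field Theories, Topological States of Matter, Higher Categories, Skein theory, Mapping class groups}

\begin{document}
\maketitle

\section{Introduction}

This paper asks how much of the diffeomorphism group of space is visible to the membrane-net TQFTs of \cite{Reisch}. We give the context in \ref{context} and describe the answer in \ref{results}.

\subsection{Context}\label{context}

\subsubsection{General motivation}
The state space of a TQFT on a spatial manifold $M$ is a representation of the mapping class group $\Mod(M)$, the group of orientation-preserving diffeomorphisms up to isotopy. In a topological code these operators are protected logical gates. In a generally covariant theory they determine the spin and statistics of topological features of space, known as geons. In topology they give linear representations of groups for which few others may be available. In each setting one first needs to know which mapping classes act nontrivially.

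\subsubsection{Dimension 3}
For surfaces, this was settled by Andersen \cite{Andersen} and by Freedman, Walker and Wang \cite{FWW}. Every non-central mapping class of a closed oriented surface acts by a non-scalar operator in $SU(2)$ Chern--Simons theory at all large levels. This property is called \emph{asymptotic faithfulness}. It gives a quantum proof of Grossman's theorem \cite{Grossman} that surface mapping class groups are residually finite.

\subsubsection{Dimension 4}
Douglas and Reutter \cite{DR} built an invariant of closed 4-manifolds from any spherical fusion 2-category $\cC$. Reisch \cite{Reisch} extended it to a TQFT and identified its state spaces with skein spaces $\Hm_\cC(M)$ of labeled foams. We thus have representations
\begin{equation}
\rho_\cC:\Mod(M)\longrightarrow GL\big(\Hm_\cC(M)\big).
\end{equation}
To our knowledge, the question of their joint faithfulness has not been answered.

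Two phenomena arise that have no analogue for surfaces. First, a 3-manifold can be twisted by $2\pi$ along an embedded sphere. Such a twist acts trivially on $\pi_1M$, so counting flat connections cannot see it. These twists underlie the proposal of Friedman and Sorkin \cite{FS} that geons can have half-integer spin, and Hendriks \cite{Hendriks} determined which of them are homotopic to the identity. Second, homotopic diffeomorphisms need not be isotopic, as Friedman and Witt \cite{FW} showed for twists in connected sums of prism manifolds.

\subsection{Introduction to the results}\label{results}

Our central result is that, for every closed connected oriented 3-manifold $M$,
\begin{equation}\label{headline}
\bigcap_{\cC}\ker\rho_\cC=\{f\in\Mod(M)\ :\ f\text{ is homotopic to the identity}\}.
\end{equation}
The same holds projectively, and a single sequence of categories suffices for all $M$. The right side is an explicit finite group $K(M)$. It is trivial unless $M$ has a prism summand whose fundamental group has cyclic Sylow 2-subgroups. No semisimple TQFT detects an element of $K(M)$, so membrane-nets see as much of $\Mod(M)$ as any semisimple theory can. The detection statement extends to manifolds with boundary, including link exteriors.

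The main difficulty is the twist along a sphere separating two summands. It acts trivially on the fundamental group, on homology and on spin structures. We show that in certain 2-group gauge theories it acts as the fermion parity enclosed by the sphere. We then build a state in which that parity is odd. This needs a class in the cohomology of a finite group that evaluates nontrivially on the summand and is killed by $\Sq^2$. It also needs a gauge group large enough that the state survives gauge averaging.

Our second result is purely topological: \emph{$\Mod(M)$ is residually finite for every closed connected oriented 3-manifold}. For irreducible $M$ this follows from the work of Antol\'in, Minasyan and Sisto on $\mathrm{Out}(\pi_1M)$ \cite{AMS}, and for sums of copies of $S^1\times S^2$ it follows from \cite{BBP}. We know of no earlier proof for general connected sums, where the sphere twists are the obstacle.

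\textbf{Important distinction: comparison with earlier work.} Reutter \cite{Reutter} proved that semisimple TQFTs are invariant under stable diffeomorphism, and interpreted the Gluck twist as a test for emergent fermions. Reutter and Schommer-Pries \cite{RSP} proved a converse to stable invariance for closed 4-manifolds with finite fundamental group, which excludes the mapping tori needed here. Our first detection lemma follows Grossman's method and rests on known separability theorems. The fermionic cocycles are those of Gu--Wen and Gaiotto--Kapustin \cite{GW,GK}. Our invisibility lemma is a stable smooth counterpart of the topological pseudo-isotopies of Kwasik and Schultz \cite{KS}. The new parts are the detection of separating twists, the resulting determination \eqref{headline} of the kernel, and residual finiteness. We do not decide whether a non-semisimple TQFT can detect $K(M)$, and for manifolds with boundary we prove only the detection direction.

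\subsection{Organization}
Section \ref{background} reviews membrane-nets, sphere twists and 2-group gauge theory, and states the results we quote. Section \ref{main} proves three detection lemmas and an invisibility lemma, and assembles them into the main theorem. Section \ref{applications} treats boundaries and residual finiteness.

\section{Background: membrane-nets, diffeomorphisms and 2-groups}\label{background}

We work over $\mathbb C$, and pass freely between smooth and PL manifolds in dimensions at most four. Cohomology has coefficients in $\Z_2=\Z/2$ unless stated otherwise. Until Section \ref{applications}, $M$ is a closed connected oriented 3-manifold and $\pi=\pi_1M$.

\subsection{Membrane-nets}
Let $\cC$ be a spherical (pre)fusion 2-category. We use two results of \cite{Reisch}.
\begin{enumerate}
\item[(M1)] The Douglas--Reutter invariant $Z_\cC$ is the partition function of an oriented Atiyah TQFT with state spaces $\mathcal H_\cC$. The operator of a cobordism is a state sum with fixed boundary labels, independent of the interior triangulation. State sums are also defined, and compose, for \emph{pinched} cobordisms, whose source and target share a subcomplex.
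\item[(M2)] $\mathcal H_\cC(M)$ is isomorphic to $\Hm_\cC(M)$, the span of $\cC$-labeled foams modulo isotopy and local relations in balls. The isomorphism is compatible with changes of triangulation.
\end{enumerate}
The operator $\rho_\cC(f)$ pushes foams forward along $f$. By the compatibility in (M2), it is the operator of the mapping cylinder of $f$. Writing $T_f$ for the mapping torus, we have
\begin{equation}
\Tr\rho_\cC(f)=Z_\cC(T_f),\qquad \dim\Hm_\cC(M)=Z_\cC(M\times S^1).
\end{equation}

\subsection{Diffeomorphisms of 3-manifolds}

\subsubsection{Sphere twists = rotations by $2\pi$}
Let $S\subset M$ be an embedded sphere, and let $R_\theta$ be the rotation of $S^2$ about a fixed axis. The \emph{sphere twist} $\tau_S$ is $(x,t)\mapsto(R_{2\pi t}x,t)$ on a collar $S\times[0,1]$, and the identity elsewhere. It has order at most two. For a union $S$ of disjoint spheres, $\tau_S$ denotes the product of their twists. Let $T(M)\subseteq\Mod(M)$ be the subgroup generated by all sphere twists.

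A \emph{holed sphere} is $S^3$ with finitely many disjoint balls removed. Arranging the balls along a circle and rotating about that circle shows that
\begin{equation}\label{holed}
\text{the product of the twists along all boundary spheres of a holed sphere is }1.
\end{equation}

The \emph{Gluck twist} along a framed 2-sphere in a 4-manifold removes its neighborhood $S^2\times D^2$ and glues it back by $(x,\theta)\mapsto(R_\theta x,\theta)$. The mapping cylinder of $\tau_S$ is the Gluck twist of $M\times[0,1]$ along $S\times\{\frac12\}$, and similarly for the mapping torus.

\subsubsection{Prime summands = particles}
Write
\begin{equation}
M=P_1\#\cdots\#P_r\#\,g(S^1\times S^2)
\end{equation}
with each $P_i\neq S^3$ irreducible. Let $\Sigma_i$ be the sphere bounding the punctured summand $P_i^\circ$, and let $\Sigma'_1,\dots,\Sigma'_g$ be non-separating spheres, one in each $S^1\times S^2$. These \emph{standard spheres} cut $M$ into the $P_i^\circ$ and one holed sphere. Put $\tau_A=\prod_{i\in A}\tau_{\Sigma_i}$ for $A\subseteq\{1,\dots,r\}$. Each $\Sigma_j'$ appears twice on the boundary of the holed sphere, so \eqref{holed} gives
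\begin{equation}\label{complement}
\tau_A=\tau_{A^c}.
\end{equation}

Every element of $T(M)$ equals $\tau_S$ for some union $S$ of standard spheres. We recall why. If a sphere meets the standard ones, surger it along an innermost disc in a standard sphere. This produces two spheres with fewer intersection circles, and by \eqref{holed} its twist is the product of theirs. A sphere disjoint from the standard ones either bounds a ball or cobounds a holed sphere with some of them, and \eqref{holed} applies again.

By geometrization, each $P_i$ is aspherical or a free quotient of $S^3$. In the second case the Sylow 2-subgroups of $\pi_1P_i$ are cyclic (possibly trivial) or generalized quaternion. We call $P_i$ \emph{even} if $\pi_1P_i$ is finite with cyclic Sylow 2-subgroups, and \emph{odd} otherwise. Define
\begin{equation}
K(M)=\langle\,\tau_{\Sigma_i}\ :\ P_i\text{ is even}\,\rangle .
\end{equation}
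The even summands are lens spaces and certain prism manifolds. A lens space has a circle action with a fixed circle, so its twist is trivial. The examples of \cite{FW} show that $K(M)$ can be nontrivial.

\subsubsection{Results we quote}
An automorphism is \emph{pointwise inner} if it sends each element to a conjugate. Hats denote profinite completions. Two 4-manifolds with the same boundary are \emph{stably diffeomorphic} if they become diffeomorphic rel boundary after connected sum with equally many copies of $S^2\times S^2$.
\begin{enumerate}
\item[(T1)] The kernel of $\Mod(M)\to\mathrm{Out}(\pi)$ is $T(M)$ \cite{McC,HW}.
\item[(T2)] If $P_i$ is even, then $\tau_{\Sigma_i}$ is homotopic to the identity \cite{Hendriks}.
\item[(G1)] The group $\pi$ is \emph{conjugacy separable}: elements that are conjugate in every finite quotient are conjugate \cite{HWZ}. In particular it is residually finite. It is also \emph{good}, so that $H^*(\pi)=\varinjlim H^*(G)$, the limit being over its finite quotients \cite{AFW}.
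\item[(G2)] Either $\pi$ is virtually polycyclic, or $M$ is Seifert fibered over a hyperbolic orbifold, or $\pi$ is acylindrically hyperbolic with no nontrivial finite normal subgroup \cite{MO,AFW}.
\item[(G3)] In an acylindrically hyperbolic group with no nontrivial finite normal subgroup, every pointwise inner automorphism is inner \cite{AMS}.
\item[(G4)] If $E$ is virtually polycyclic and $H\le E$, then the centralizer $C_E(H)$ is dense in $C_{\widehat E}(H)$ \cite{RSZ}.
\item[(S1)] Let $V_0,V_1$ be compact connected oriented 4-manifolds with the same boundary and Euler characteristic. Suppose $V_0\cup\overline{V_1}$ has a spin structure and a map to $B\Gamma$ which induces isomorphisms $\pi_1V_i\cong\Gamma$, and that it represents zero in $\Omega_4^{\rm Spin}(B\Gamma)$. Then $V_0$ and $V_1$ are stably diffeomorphic \cite[Theorem 2]{Kreck}.
\item[(S2)] Call an oriented 4D TQFT \emph{semisimple} if the commutative Frobenius algebras it assigns to $S^3$ and $S^2\times S^1$ are semisimple. Such a theory assigns equal operators to stably diffeomorphic connected cobordisms \cite[Theorem A]{Reutter}.
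\end{enumerate}

\subsection{The path integral for 2-groups}

A \emph{model} is a pair $(X,\omega)$, where $X$ is a connected space with finite $\pi_1$ and $\pi_2$ and no higher homotopy, and $\omega\in H^4(X)$. Douglas and Reutter \cite{DR} associate to it a spherical fusion 2-category $\cC(X,\omega)$ of twisted 2-group-graded 2-vector spaces, whose state sum is the Yetter--Dijkgraaf--Witten invariant. Grouping the states by homotopy class, this invariant is
\begin{equation}\label{pathintegral}
Z(W)=\sum_{[\Phi]\in[W,X]}\frac{|\pi_2(\Map(W,X),\Phi)|}{|\pi_1(\Map(W,X),\Phi)|}\,(-1)^{\int_W\Phi^*\omega}.
\end{equation}
It is a homotopy invariant, it ignores the orientation, and it is multiplicative under products of models. The weights are homotopy cardinalities, so the sum can be computed fiber by fiber along any fibration \cite[\S2.1]{RSP}. We need two families.

The \emph{bosonic model} of a finite group $G$ is $(BG,0)$.

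For a \emph{fermionic model}, take a finite group $G$ and a normalized cocycle $n\in Z^3(G)$ with $\Sq^2[n]=0$. Choose a normalized cochain $\nu$ with $\delta\nu=n\cup_1n$. Let $X(G,n)\to BG$ be the fibration with fiber $K(\Z_2,2)$ classified by $n$. A simplicial map to $X(G,n)$ consists of a map $a$ to $BG$ and a 2-cochain $b$ with $\delta b=a^*n$. Set
\begin{equation}
\omega=b\cup b+b\cup_1\delta b+a^*\nu .
\end{equation}
The mod 2 identity $\delta(u\cup_1v)=\delta u\cup_1v+u\cup_1\delta v+u\cup v+v\cup u$ shows that $\omega$ is a cocycle. For a 2-cocycle $\beta$, it also gives
\begin{equation}\label{shift}
\omega(a,b+\beta)=\omega(a,b)+\beta\cup\beta+\delta(\beta\cup_1b).
\end{equation}
On a closed spin 4-manifold $\int\beta^2=0$. There, $\int\omega$ depends only on the homotopy class of the underlying map to $BG$.

\subsection{Summarizing table}
The proof treats the following four cases.
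\begin{center}
\begin{tabular}{||c c||}
\hline
mapping class & detected by\\
\hline\hline
outside $T(M)$ & a bosonic model\\
\hline
$\tau_S$, where $S$ contains some $\Sigma_j'$ & the fermionic model with $G=1$\\
\hline
$\tau_A$, where $A$ and $A^c$ both contain odd summands & a fermionic model\\
\hline
inside $K(M)$ & no semisimple TQFT\\
\hline
\end{tabular}
\end{center}

\section{Faithfulness of the membrane-net representations}\label{main}

\subsection{Main definitions and goal}

Fix a model, and let $\mathcal M=\Map(M,X)$. A loop in $\mathcal M$ based at $\varphi$ is a map $M\times S^1\to X$. Integrating $\omega$ over it defines a homomorphism $\pi_1(\mathcal M,\varphi)\to\Z_2$. We call $[\varphi]$ \emph{admissible} if this homomorphism vanishes.

Consider the restriction $\Map(T_f,X)\to\mathcal M$. Its fiber over $\varphi$ is the space of paths from $\varphi$ to $\varphi\circ f$. If this space is nonempty, its components form a torsor over $\pi_1(\mathcal M,\varphi)$, and each has fundamental group $\pi_2(\mathcal M,\varphi)$. So the contribution of $[\varphi]$ to \eqref{pathintegral} is the average of $(-1)^{\int\omega}$ over the torsor. The average is $\pm1$ if $\varphi$ is admissible and zero otherwise. Hence
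\begin{equation}\label{trace}
Z(T_f)=\sum_{\substack{[\varphi]\text{ admissible}\\ \varphi\circ f\simeq\varphi}}\pm1,\qquad\qquad Z(M\times S^1)=\#\{\text{admissible }[\varphi]\}.
\end{equation}
In a bosonic model every class is admissible and every sign is $+1$. In a fermionic model the constant map is admissible. Indeed, a loop based at it has an underlying map to $BG$ that factors through $S^1$ up to homotopy. That map has a lift factoring through $S^1$, on which $\int\omega=0$. Since $M\times S^1$ is spin, \eqref{shift} gives $\int\omega=0$ for every lift.

We say that a model \emph{detects} $f$ if
\begin{equation}
|Z(T_f)|<Z(M\times S^1).
\end{equation}

\paragraph{Consequences of detection} \emph{If $(X,\omega)$ detects $f$, then:}
\begin{enumerate}
\item \emph{$\rho_{\cC(X,\omega)}(f)$ is not a scalar;}
\item \emph{$f$ is not homotopic to the identity;}
\item \emph{$f$ has nontrivial image in a finite quotient of $\Mod(M)$.}
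\end{enumerate}

\textbf{proof:} The manifolds $T_f$ and $T_{f^{-1}}$ differ only in orientation, so $\rho(f)$ and $\rho(f)^{-1}$ have the same trace. If $\rho(f)=\lambda$, then $\lambda=\pm1$, contradicting detection. If $f\simeq1$, then $T_f\simeq M\times S^1$, again a contradiction.

For the last claim, let $\rho'$ be the semisimplification of $\rho$. Its image spans a semisimple algebra, on which the trace form is non-degenerate. Choose a basis $\rho'(f_1),\dots,\rho'(f_m)$ of this algebra. Then $\rho'(h)$ is determined by the numbers $\Tr\rho(hf_i)$, which take finitely many values by \eqref{trace}. So $\rho'$ has finite image. Finally, $\rho'(f)\ne1$ because its trace is not the dimension. $\blacksquare$

Our goal is to detect every $f\notin K(M)$, and to show that $K(M)$ is invisible.

\subsection{The 1st detection lemma}

\paragraph{Detection lemma I} \emph{Every $f\notin T(M)$ is detected by a bosonic model.}

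\textbf{proof:} Let $\phi\in\Aut(\pi)$ represent $f$. For the model $BG$, \eqref{trace} counts the fixed points of $\phi$ on $\mathrm{Hom}(\pi,G)/G$. Suppose no bosonic model detects $f$, so that $\phi$ fixes all these sets pointwise. By (T1) it suffices to show that $\phi$ is inner.

The automorphism $\phi$ induces an inner automorphism of every finite characteristic quotient of $\pi$. By compactness, it is conjugation by some $\hat g\in\widehat\pi$. By (G1), it is pointwise inner. We go through the cases of (G2). The acylindrically hyperbolic case is (G3).

Suppose $\pi$ is virtually polycyclic. Then so is $E=\pi\rtimes_\phi\langle t\rangle$. The element $\hat g^{-1}t\in\widehat E$ centralizes $\pi$ and maps to $1\in\widehat\Z$. By (G4), the image of $C_E(\pi)$ in $\Z$ is dense in $\widehat\Z$, so it is all of $\Z$. Thus $g^{-1}t$ centralizes $\pi$ for some $g\in\pi$, and $\phi$ is inner.

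Suppose $M$ is Seifert fibered over a hyperbolic orbifold, with regular fiber $h$. The group $\Delta=\pi/\langle h\rangle$ acts faithfully and cocompactly on the hyperbolic plane, without reflections. Let $w:\pi\to\{\pm1\}$ be the orientation character of this action, so that $xhx^{-1}=h^{w(x)}$. The centralizer in $\Delta$ of an element of infinite order acts faithfully on its axis by translations, and is therefore infinite cyclic.

Being pointwise inner, $\phi$ preserves $\langle h\rangle$ and induces a pointwise inner automorphism of $\Delta$. By (G3), we may compose with an inner automorphism and assume that $\phi$ is trivial on $\Delta$. If $\phi(h)=h^{\epsilon}$, then $\phi$ acts by $\epsilon$ on
\begin{equation}
H_3(M;\mathbb Q)=H_3(\pi;\mathbb Q)\cong H_2\big(\Delta;H_1(\langle h\rangle;\mathbb Q)\big).
\end{equation}
As $f$ preserves orientation, $\epsilon=1$. Hence $\phi(x)=h^{c(x)}x$, where
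\begin{equation}
c(xy)=c(x)+w(x)c(y),\qquad c(h)=0 .
\end{equation}

We claim that $c(x)=0$ whenever $w(x)=1$. If the image $\bar x\in\Delta$ has finite order, a power of $x$ lies in $\langle h\rangle$ and the claim follows. Otherwise write $x=h^ky^m$, where $\bar y$ generates the centralizer of $\bar x$.
\begin{itemize}
\item If $w(y)=-1$, then $m$ is even and $c(y^2)=0$, so $c(x)=0$.
\item If $w(y)=1$, write $\phi(x)=gxg^{-1}$. Then $\bar g$ centralizes $\bar x$, so $g$ lies in the abelian group $\langle h,y\rangle$. Therefore $\phi(x)=x$.
\end{itemize}
If $w$ is trivial, we conclude that $\phi=1$. If not, choose $y$ with $w(y)=-1$. Its image is a glide reflection, and we may choose $y$ so that $\bar y$ generates its own centralizer. Then $\phi(y)=gyg^{-1}$ with $g=h^jy^i$, so $\phi(y)=h^jyh^{-j}$. Thus $\phi$ agrees with conjugation by $h^j$ on $y$ and on $\ker w$, and hence everywhere. $\blacksquare$

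\subsection{Twisting = fermion parity}

Fix a fermionic model. For a map $\varphi$ to $X$ and a sphere $S$ in its domain, let $\varphi[S]\in\pi_2X=\Z_2$ be the class of $\varphi|_S$. For a union of spheres we take the sum. One can think of $\varphi[S]$ as the fermion parity flowing through $S$.

\paragraph{Parity formula} \emph{For every union $S\subset M$ of disjoint spheres,}
\begin{equation}\label{parity}
Z(T_{\tau_S})=\sum_{[\varphi]\text{ admissible}}(-1)^{\varphi[S]} .
\end{equation}
\emph{In particular, the model detects $\tau_S$ if some admissible $\varphi$ has $\varphi[S]=1$.}

\textbf{proof:} Let $W=M\times S^1$, and let $W'=T_{\tau_S}$ be its Gluck twist along $S\times\{0\}$. Let $p$ be a pole of the rotations $R_\theta$. Let $W_0$ be the exterior of $S\times\{0\}$, together with the disc $\{p\}\times D^2$ for each component of $S$. The regluing fixes $\{p\}\times S^1$, so both $W$ and $W'$ are obtained from $W_0$ by attaching 4-cells. Since $X$ has no homotopy above degree two, restriction gives equivalences
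\begin{equation}
\Map(W,X)\simeq\Map(W_0,X)\simeq\Map(W',X).
\end{equation}
Let $\Phi$ and $\Phi'$ be maps on $W$ and $W'$ that agree on $W_0$. The difference $\int_{W'}\Phi'^*\omega-\int_W\Phi^*\omega$ is a sum over the components of $S$. Each term is the integral of $\omega$ over the manifold $Y$ obtained by gluing the old and new copies of $S^2\times D^2$.

This $Y$ is the nontrivial $S^2$-bundle over $S^2$. It is simply connected, so its map to $X$ deforms into the fiber $K(\Z_2,2)$, where $\omega=b^2$. The class $w_2(Y)$ is Poincar\'e dual to the fiber sphere, so
\begin{equation}
\int_Yb^2=\int_Yw_2\cup b=b[S^2].
\end{equation}
The total difference is therefore $\Phi[S]$, which depends only on $\Phi|_M$. Summing over the fibers of $\Map(W,X)\to\mathcal M$ as in \eqref{trace} gives \eqref{parity}.

The constant map is admissible and contributes $+1$. So a single term $-1$ makes the inequality $|Z(T_{\tau_S})|<Z(M\times S^1)$ strict. $\blacksquare$

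\subsection{The 2nd and 3rd detection lemmas}

\paragraph{Detection lemma II} \emph{If a union $S$ of standard spheres contains some $\Sigma_j'$, then $\tau_S$ is detected by the fermionic model with $G=1$.}

\textbf{proof:} Here $[M,X]=H^2(M)$, and every class is admissible by \eqref{shift}. Since $[S]\neq0$ in $H_2(M;\Z_2)$, some $b\in H^2(M)$ has $b[S]=1$. Apply the parity formula. $\blacksquare$

For a separating sphere, the parity must be sourced by the topology on each side. The next lemma shows that every odd summand can act as a source.

\paragraph{Source lemma} \emph{Let $P$ be odd. There are a finite group $G$ with $|G|\ge3$, a surjection $a:\pi_1P\to G$ and a class $n\in H^3(G)$ such that}
\begin{equation}
\int_Pa^*n=1,\qquad \Sq^2n=0 .
\end{equation}

\textbf{proof:} Suppose $P$ is aspherical. By goodness (G1), the generator of $H^3(P)=H^3(\pi_1P)$ is pulled back from a class $n$ on a finite quotient. The class $\Sq^2n$ pulls back to $H^5(P)=0$. By goodness again, it already vanishes on some larger finite quotient, which we take for $G$.

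Suppose instead that $G=\pi_1P$ is finite, with generalized quaternion Sylow 2-subgroup $Q$. The fundamental class of $P$ generates $H_3(G;\Z)=\Z/|G|$. As $|G|$ is even, some $n\in H^3(G)$ evaluates to $1$ on it. The subring of $H^*(Q)$ generated in degree one is
\begin{equation}
\Z_2[x,y]/(x^2+xy+y^2,\ x^2y+xy^2)\qquad\text{or}\qquad \Z_2[x,y]/(xy,\ x^3+y^3),
\end{equation}
according as $|Q|=8$ or $|Q|>8$. It contains $H^3(Q)$ and vanishes in degrees at least four \cite[\S IV.2]{AM}. By the Cartan formula, $\Sq^2$ preserves this subring, so $\Sq^2(n|_Q)=0$. Restriction to a Sylow 2-subgroup is injective, so $\Sq^2n=0$.

In both cases $n\ne0$ and $\Sq^2n=0$. This excludes $G=1$. It also excludes $G=\Z_2$, where $\Sq^2(x^3)=x^5\neq0$. $\blacksquare$

Two such sources give a field configuration with odd parity on each side. It need not be admissible, because the gauge transformations that fix it may act by a sign. We remove this obstruction by enlarging the gauge group.

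\paragraph{Detection lemma III} \emph{If both $A$ and $A^c$ contain the index of an odd summand, then $\tau_A$ is detected by a fermionic model.}

\textbf{proof:} Renumber so that $P_1$ and $P_2$ are odd, with $1\in A$ and $2\notin A$. Let $(G_i,a_i,n_i)$ be given by the source lemma for $P_i$. On $H=G_1\times G_2$, put $n=n_1+n_2$. Then $\Sq^2n=0$, so we may choose cochain representatives $n$ and $\nu$ on $H$. Define
\begin{equation}
V=\mathbb F_3[H],\qquad G=V\rtimes H ,
\end{equation}
and pull $n$ and $\nu$ back to $G$. This gives a fermionic model $X(G,n)$, whose class $\omega$ is pulled back along the natural map to $X(H,n)$.

Let $v\in V$ be the basis vector of the identity of $H$. The group $\pi$ is the free product of the $\pi_1P_i$ and a free group. Define $a:\pi\to G$ by
\begin{equation}
a|_{\pi_1P_1}=a_1,\qquad a|_{\pi_1P_2}=v\,a_2\,v^{-1},
\end{equation}
and let $a$ be trivial on the remaining factors.

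\emph{Step 1: the centralizer of $a(\pi)$ lies in $V$.} Let $uh$ centralize $a(\pi)$, with $u\in V$ and $h\in H$. Since it commutes with $G_1$, the vector $u$ is $G_1$-invariant. Since $v^{-1}(uh)v=(u-v+h\cdot v)\,h$ commutes with $G_2$, the vector $u-v+h\cdot v$ is $G_2$-invariant. View $F=h\cdot v-v$ as a function on $G_1\times G_2$. It is then the sum of a function of the first variable and a function of the second, so
\begin{equation}
F(x,y)=F(x,y_0)+F(x_0,y)-F(x_0,y_0)
\end{equation}
for all $x_0,y_0$. The support of $F$ has at most two points. As $|G_i|\geq3$, we can choose $x_0$ and $y_0$ different from their coordinates. Then $F=0$, which means $h=1$.

\emph{Step 2: $a$ lifts to a map $\varphi$ with odd parity.} Represent $a$ by a map $M\to BG$ that is constant outside the interiors of $P_1^\circ$ and $P_2^\circ$. Conjugation by $v$ is invisible in $H$, so $\int_{P_i}a^*n$ equals $1$ for $i=1,2$ and $0$ otherwise. Thus $\int_Ma^*n=0$, and there is a cochain $b$ with $\delta b=a^*n$. Let $\varphi=(a,b)$. By Stokes' formula,
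\begin{equation}
\varphi[\Sigma_i]=b[\Sigma_i]=\int_{P_i}a^*n .
\end{equation}
Therefore $\sum_{i\in A}\varphi[\Sigma_i]=1$.

\emph{Step 3: $\varphi$ is admissible.} Let $\Phi:M\times S^1\to X(G,n)$ extend $\varphi$. Its holonomy around $S^1$ centralizes $a(\pi)$, so it maps to $1\in H$ by Step 1. Hence $\Phi$ and $\varphi\circ\mathrm{pr}_M$ induce homotopic maps to $BH$. Apply \eqref{shift} in the model $X(H,n)$, on the spin manifold $M\times S^1$. It shows that the two maps have the same integral of $\omega$. That integral vanishes, because $\varphi\circ\mathrm{pr}_M$ factors through a 3-manifold.

The parity formula now applies. $\blacksquare$

\subsection{The invisibility lemma}

\paragraph{Invisibility lemma} \emph{If $f\in K(M)$, then the mapping cylinder of $f$ is stably diffeomorphic to $M\times[0,1]$.}

\textbf{proof:} The property is closed under composition, so it suffices to treat the twist along the boundary of an even summand $P$. Put $\Gamma=\pi_1P$.

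We first check that $\Omega_4^{\rm Spin}(B\Gamma)=\Z$, detected by the signature. Apart from $\Omega_4^{\rm Spin}=\Z$, the terms of total degree four in the Atiyah--Hirzebruch spectral sequence are
\begin{equation}
E^2_{2,2}=H_2(\Gamma;\Z_2),\qquad E^2_{3,1}=H_3(\Gamma;\Z_2),\qquad E^2_{4,0}=H_4(\Gamma;\Z).
\end{equation}
The last vanishes because $\Gamma$ acts freely on $S^3$. The differential $E^2_{4,1}\to E^2_{2,2}$ is dual to $\Sq^2$. The differential $E^2_{5,0}\to E^2_{3,1}$ is reduction mod 2 followed by the dual of $\Sq^2$ \cite{Teichner}. For a cyclic 2-group $C$, the maps $\Sq^2:H^k(C)\to H^{k+2}(C)$ are isomorphisms for $k=2,3$, and $H_5(C;\Z)\to H_5(C;\Z_2)$ is onto. So both differentials are onto for $C$. If $C$ is a Sylow 2-subgroup of $\Gamma$, then $H_*(C;\Z_2)\to H_*(\Gamma;\Z_2)$ is onto. By naturality, both differentials are onto for $\Gamma$ too.

Now push the twisting sphere $\Sigma$ into the interior of $P^\circ$. Let $V_0=P^\circ\times[0,1]$, and let $V_1$ be its Gluck twist along $\Sigma\times\{\frac12\}$. The double of $V_0$ is $(P^\circ\times S^1)\cup(S^2\times D^2)$, and $\Sigma$ is isotopic in it to $S^2\times\{0\}$. So $W=V_0\cup\overline{V_1}$ is obtained from $P\times S^1$ by surgery on $\{\mathrm{pt}\}\times S^1$, with one of the two framings.

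Either framing is compatible with a suitable spin structure on $P\times S^1$. Hence $W$ is spin, and it has signature zero. The inclusions of $V_0$ and $V_1$ induce isomorphisms onto $\pi_1W=\Gamma$. Thus $W$ represents zero in $\Omega_4^{\rm Spin}(B\Gamma)$, and by (S1) $V_0$ and $V_1$ are stably diffeomorphic. Extend this diffeomorphism by the identity over the rest of $M\times[0,1]$. $\blacksquare$

To apply (S2), we must know that the theories of \cite{Reisch} are semisimple. This is the expected consequence of locality, and the argument is the familiar one for two-dimensional state sums \cite{FHK}.

\paragraph{Semisimplicity lemma} \emph{The TQFT $\mathcal H_\cC$ is semisimple for every $\cC$.}

\textbf{proof:} Let $Y$ be $D^3$ or $S^2\times[0,1]$. Let $V$ be the product cobordism from $Y$ to $Y$, pinched along $\partial Y$. So $V$ is $D^4$ or $S^2\times D^2$, and the algebra in question is $\mathcal A=\mathcal H_\cC(\partial V)$. Its counit $\varepsilon$ is the operator of $V$. Its product is the operator of $V$ with two smaller copies of $V$ removed.

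Let $V^\circ$ be $V$ with one smaller copy removed. Triangulate it so that the two ends are triangulated alike, and finely enough for the gluings below to be simplicial. For a labeling $c$ of $\partial Y$, let $H(Y;c)$ be the finite-dimensional space of lattice states on $Y$ extending $c$. The state sum on $V^\circ$, with $z\in\mathcal A$ inserted on the inner boundary, is an operator $L_c(z)$ on $H(Y;c)$.

Stacking two copies of $V^\circ$ gives the same manifold as gluing the product cobordism into the hole of one copy. By (M1),
\begin{equation}
L_c(z)L_c(z')=L_c(zz').
\end{equation}
Gluing the two ends of $V^\circ$ to each other gives a copy of $V$. Sorting its state sum by the labels on $\partial Y$, we obtain
\begin{equation}
\varepsilon(z)=\sum_c\mu(c)\,\Tr L_c(z),
\end{equation}
where $\mu(c)$ is the product of the weights of the simplices of $\partial Y$.

If $z$ is nilpotent, then so is $L_c(zz')$ for all $c$ and $z'$. Hence $\varepsilon(zz')=0$ for all $z'$, and $z=0$ because the Frobenius form is non-degenerate. A finite-dimensional commutative algebra without nonzero nilpotents is semisimple. $\blacksquare$

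\subsection{The kernel of the membrane-net representations}

\paragraph{Theorem A} \emph{Let $M$ be a closed connected oriented 3-manifold and let $f\in\Mod(M)$. The following are equivalent:}
\begin{enumerate}
\item[(a)] \emph{$f$ acts by a scalar on $\Hm_\cC(M)$ for every spherical fusion 2-category $\cC$;}
\item[(b)] \emph{$f$ acts as the identity on $\Hm_\cC(M)$ for every $\cC$;}
\item[(c)] \emph{$f$ acts as the identity in every semisimple oriented 4D TQFT;}
\item[(d)] \emph{$f$ is homotopic to the identity;}
\item[(e)] \emph{$f\in K(M)$.}
\end{enumerate}
\emph{Moreover, there is a sequence $\cC_1,\cC_2,\dots$, independent of $M$, such that every $f\notin K(M)$ acts by a non-scalar operator on $\Hm_{\cC_k}(M)$ for all large $k$.}

\textbf{proof:} We first show that every $f\notin K(M)$ is detected by a bosonic or fermionic model. If $f\notin T(M)$, use detection lemma I. Otherwise $f=\tau_S$ for a union $S$ of standard spheres. If $S$ contains some $\Sigma'_j$, use detection lemma II. In the remaining case $f=\tau_A=\tau_{A^c}$ by \eqref{complement}. As $f\notin K(M)$, both $A$ and $A^c$ contain an odd summand, and detection lemma III applies.

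By the consequences of detection, each of (a) and (d) implies (e). The implication (e)$\Rightarrow$(d) is (T2). The invisibility lemma and (S2) give (e)$\Rightarrow$(c). The semisimplicity lemma gives (c)$\Rightarrow$(b), and (b)$\Rightarrow$(a) is immediate.

For the last statement, enumerate the countably many bosonic and fermionic models. Let $\cC_k$ be the category of the product of the first $k$. By \eqref{trace}, each factor has $|Z(T_f)|\le Z(M\times S^1)$ and $Z(M\times S^1)\geq1$. So once one factor detects $f$, the product does too. $\blacksquare$

\textbf{Remark: emergent fermions are necessary.} Following \cite{Reutter}, a theory has no emergent fermions if the Gluck twist acts trivially on its state space for $S^2\times S^1$. In such a theory, Gluck twisting a cobordism does not change its operator, so $T(M)$ acts trivially. Bosonic models are of this kind: the Gluck twist is an involution whose trace equals the dimension, by \eqref{trace}. Together with detection lemma I, this shows that the common kernel of the membrane-net theories without emergent fermions is exactly $T(M)$.

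\section{Applications}\label{applications}

\subsection{Boundaries, loops and half-integer spin}

Let $N$ be a compact connected oriented 3-manifold, and let $c$ be a labeled net on $\partial N$. Define $\Hm_\cC(N;c)$ as the span of the foams that meet the boundary transversely in $c$, modulo interior isotopies and local relations. Diffeomorphisms that are the identity near $\partial N$ act on this space. When $N$ is a link exterior, they include the motions of framed loop excitations that return each loop to its initial position.

\paragraph{Corollary} \emph{If such a diffeomorphism $f$ is not homotopic to the identity rel $\partial N$, then it acts nontrivially on $\Hm_\cC(N;c)$ for some $\cC$ and $c$.}

\textbf{proof:} Suppose $f$ acts trivially on all these spaces. Extend it by the identity to a diffeomorphism $f'$ of the double $DN=N\cup\overline N$. Any foam in $DN$ can be made transverse to $\partial N$, so $f'$ acts trivially on every $\Hm_\cC(DN)$. By Theorem A, $f'$ is homotopic to the identity.

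Compose this homotopy with the folding map $DN\to N$. On one half we get a homotopy from $f$ to $1_N$, and on the other a homotopy from $1_N$ to itself. The two agree on $\partial N$. Follow the first by the reverse of the second. This is a path from $f$ to $1_N$ whose image under the fibration $\Map(N,N)\to\Map(\partial N,N)$ is a contractible loop. So $f$ is homotopic to $1_N$ rel $\partial N$. $\blacksquare$

For example, let $P$ be odd. The $2\pi$ rotation of $P^\circ$ doubles to the twist in $P\#\overline P$, which is detected. Being an involution, the rotation has eigenvalue $-1$ on some space $\Hm_\cC(P^\circ;c)$. So every odd geon has half-integer spin in some membrane-net theory.

\subsection{Residual finiteness}

We say that an element of a group \emph{survives} if it lies outside some subgroup of finite index. Every element of $\Mod(M)$ outside $K(M)$ is detected, and therefore survives. The finite group $K(M)$ needs one non-homotopical tool. It is a version, with extra structure, of the passage from a manifold to its prime summands. The proof uses Hatcher's surgery on sphere systems \cite{Hatcher}, in the form developed by Boyd, Bregman and Steinebrunner \cite{BBS}.

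Let $\xi$ consist of a spin structure and a principal $G$-bundle on $M$, with $G$ finite. Write $\Aut(M,\xi)$ for the group of isotopy classes of orientation-preserving diffeomorphisms equipped with lifts to both structures. The restriction of $\xi$ to $P_i^\circ$ extends uniquely over $P_i$.

\paragraph{Splitting lemma} \emph{There is a homomorphism $s:\Aut(M,\xi)\to\Aut(\bigsqcup_iP_i,\xi)$ which, on automorphisms that preserve the system of standard spheres, is given by restricting to the $P_i^\circ$ and capping off.}

\textbf{proof:} Call a finite system of disjoint spheres \emph{complete} if cutting along it and capping off with balls leaves only irreducible manifolds. Inessential spheres are allowed. Let $\mathcal P$ be the poset of complete systems, not taken up to isotopy, ordered by inclusion. Any system containing a complete one is complete.

\emph{Step 1: $\mathcal P$ is contractible.} Take a finite subposet, and a complete system $\Sigma_0$ transverse to all the spheres occurring in it. If any of these spheres meet $\Sigma_0$, choose a disc $D\subset\Sigma_0$ that is bounded by an intersection circle and is minimal under inclusion. Say $\partial D$ lies on the sphere $\sigma$. By minimality, $D$ misses every occurring sphere that is disjoint from $\sigma$, and its interior misses $\sigma$. Surgering a parallel copy of $\sigma$ along $D$ gives spheres $\sigma',\sigma''$, disjoint from every occurring system that contains $\sigma$. For those systems, consider
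\begin{equation}
\Sigma\ \subseteq\ \Sigma\cup\{\sigma',\sigma''\}\ \supseteq\ (\Sigma\setminus\{\sigma\})\cup\{\sigma',\sigma''\},
\end{equation}
and leave the other systems unchanged. The last system is complete, since $\sigma,\sigma',\sigma''$ cobound a holed sphere. Both assignments preserve order, so they define a homotopy of the subposet. This lowers the total number of intersection circles. When none remain, $\Sigma\subseteq\Sigma\cup\Sigma_0\supseteq\Sigma_0$ contracts the subposet.

\emph{Step 2: construction of $s$.} For $\Sigma\in\mathcal P$, let $F(\Sigma)$ be the union of the capped-off pieces other than $S^3$, with their induced structures. If $\Sigma\subseteq\Sigma'$, irreducibility shows that $F(\Sigma)$ and $F(\Sigma')$ are obtained from a common submanifold of $M$ by adding balls. An isomorphism defined outside finitely many balls extends over them, uniquely up to isotopy \cite{Cerf}. So $F$ is a functor from $\mathcal P$ to the groupoid of closed structured 3-manifolds and isotopy classes of isomorphisms.

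By Step 1, all the $F(\Sigma)$ are canonically identified with one another, and hence with $\bigsqcup_iP_i$. An automorphism $f$ of $(M,\xi)$ induces maps $F(\Sigma)\to F(f\Sigma)$ that are natural in $\Sigma$. This defines a homomorphism $f\mapsto s(f)$, which may be computed on any $\Sigma$.

Finally, by fragmentation of isotopies, an automorphism isotopic to the identity is a product of automorphisms supported in balls. For each of these, choose $\Sigma$ disjoint from the ball to see that $s$ is trivial on it. $\blacksquare$

\paragraph{Theorem B} \emph{The mapping class group of every closed connected oriented 3-manifold is residually finite.}

\textbf{proof:} Let $1\neq f\in K(M)$. We must show that $f$ survives. Write $f=\tau_A$, and number the summands so that $\pi_1P_1$ is finite. Since $f\ne1$, the manifold $M$ is not prime. So $\pi$ is a nontrivial free product and has trivial center.

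Let $\Mod_*(M)$ be the mapping class group relative to a ball $B$ inside the holed sphere. Evaluation on an oriented frame gives the exact sequence
\begin{equation}\label{frames}
\pi_1\mathrm{Diff}(M)\to\pi_1\mathrm{Fr}(M)\to\Mod_*(M)\to\Mod(M)\to1 .
\end{equation}
A loop of frames acts on $\pi$ as conjugation by its underlying loop. The loops of frames whose underlying loop is trivial give $1$ and the twist along $\partial B$. By \eqref{holed}, the latter is $\tau_A\tau_{A^c}$.

\emph{Step 1: if $\tau_J\ne1$ in $\Mod(M)$, then $\tau_J$ survives in $\Mod_*(M)$.}
Suppose $J$ contains an odd summand. Replacing $B$ by a punctured 3-torus defines a homomorphism $\Mod_*(M)\to\Mod(M\#T^3)$. The torus is odd, so the image of $\tau_J$ survives by detection lemma III.

Otherwise every summand in $J$ has finite fundamental group. For some $i\in J$, the boundary twist is nontrivial in $\Mod_*(P_i)$. Let $\xi$ consist of a spin structure and the bundle of the projection $\pi\to G=\pi_1P_i$. A finite-index subgroup of $\Mod_*(M)$ preserves this projection and the spin structure. Its elements lift to $\xi$ uniquely, by requiring the lift to be the identity over $B$. Apply $s$, and pass to the finite-index subgroup that preserves the component $P_i$. We obtain a homomorphism to $\Aut(P_i,\xi)$. This group is finite, because $\Mod(P_i)$ embeds in $\mathrm{Out}(G)$ by (T1).

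Place the twisting collars in the holed sphere. Then $\tau_J$ maps to the \emph{spin flip}, which is the identity on $P_i$ and on the $G$-bundle, and is $-1$ on the spin structure. If the flip were trivial, some loop of diffeomorphisms of $P_i$ would move a frame around a loop with trivial $G$-holonomy and nontrivial spin holonomy. Since $G=\pi_1P_i$, that loop is the $2\pi$ rotation. Then \eqref{frames} for $P_i$ would make the boundary twist trivial, contrary to the choice of $i$. So $\tau_J$ survives.

\emph{Step 2: descent to $\Mod(M)$.} Let $\Gamma\subseteq\Mod_*(M)$ be the subgroup whose action on $\pi$ preserves $\pi_1P_1$. The group $\pi$ has finitely many conjugacy classes of maximal finite subgroups, and every inner automorphism is realized in \eqref{frames}. So the image of $\Gamma$ has finite index in $\Mod(M)$. A nontrivial free factor is its own normalizer, so the kernel $\Lambda$ of $\Gamma\to\Mod(M)$ is finite.

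Each element of the coset $\tau_A\Lambda$ either equals $\tau_A$ or $\tau_{A^c}$, or acts nontrivially on $\pi$. The first two survive by Step 1, since both represent $f\neq1$. The others act nontrivially on a finite characteristic quotient of $\pi$, because $\pi$ is finitely generated and residually finite. Hence some finite-index subgroup of $\Gamma$ misses the whole finite coset $\tau_A\Lambda$. Its image has finite index in $\Mod(M)$ and does not contain $f$. $\blacksquare$

\end{document}
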